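# The Fischer decomposition of entire functions: a proof of Shapiro's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every nonzero polynomial $P$ in any number of variables, $f\mapsto P^*(D)(Pf)$ is a bijection of the space of entire functions. This settles a conjecture of H. S. Shapiro, Problem 7.61 in Hayman and Lingham's collection. We prove the corresponding decomposition for every polynomial ideal. We also prove the related conjecture that $f\mapsto P^*(D)((P-1)f)$ is bijective for nonconstant homogeneous $P$.

## 1. Introduction

Let $\mathcal O$ be the space of entire functions on $\mathbb C^d$, with locally uniform convergence. Let $\mathrm{Exp}$ be the subspace of functions of exponential type. Let $\mathcal F$ be the Fock space, with inner product
$$(f,g)=\pi^{-d}\int_{\mathbb C^d} f\bar g\,e^{-|z|^2}=\sum_\alpha \alpha!\,f_\alpha\overline{g_\alpha},$$
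where $f_\alpha,g_\alpha$ are Taylor coefficients. For a polynomial $P$, put $P^*(z)=\overline{P(\bar z)}$, and let $D=(\partial_{z_1},\dots,\partial_{z_d})$. For an ideal $I\subset\mathbb C[z]$, put
$$\mathcal N(I)=\{h\in\mathcal O: P^*(D)h=0\text{ for all }P\in I\}.$$

**Conjecture A** (Shapiro [Sh, p. 517], [HL, Problem 7.61]). For every polynomial $P\ne0$, the map $f\mapsto P^*(D)(Pf)$ is a bijection of $\mathcal O$. Equivalently, every entire function is uniquely $Pf+h$ with $f,h$ entire and $P^*(D)h=0$.

**Conjecture B** (studied in [KS], stated in [AR1, §1]). For every nonconstant homogeneous $P$, the map $f\mapsto P^*(D)((P-1)f)$ is a bijection of $\mathcal O$.

### Previous results

To my knowledge, the best previous results are the following.

- Newman and Shapiro [NS1, NS2] proved the decomposition of Conjecture A inside $\mathcal F$.
- Shapiro [Sh] proved Conjecture A for homogeneous $P$.
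- Meril and Yger [MY] proved uniqueness for $\deg P\le2$, and for weighted homogeneous systems that form a regular sequence in every order.
- In their proof of the Arveson–Douglas conjecture, Bruce and Dor-On [BD, Proposition 4.2] showed for every ideal that $h\in I\mathcal O\cap\mathcal N(I)$ vanishes *provided* $|h(z)|\le C(1+|z|)^Ne^{|z|^2/2}$. See also [DFT, Theorem 6.1].
- Conjecture B is known in special cases, such as $d=1$, $\deg P=1$, $P=z_1^k$ and $P=\sum z_j^2$. There are also results for functions of restricted growth. See [MS, KS, AR1, AR2].

### New results

Let $\Pi_I$ be the orthogonal projection of $\mathcal F$ onto $I^\perp$.

**Theorem 1.** *Let $I\subset\mathbb C[z_1,\dots,z_d]$ be any ideal. Then $\Pi_I(\mathrm{Exp})\subset \mathrm{Exp}$, and*
$$\mathcal O=I\mathcal O\oplus\mathcal N(I),\qquad \mathrm{Exp}=I\,\mathrm{Exp}\oplus(\mathcal N(I)\cap \mathrm{Exp}).$$
*In particular, Conjecture A is true.*

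**Theorem 2.** *Conjecture B is true.*

### The idea

Berezin, Kuijlaars and Parra [BKP], building on Lee and Yang [LY], show that orthogonality for the planar weight $|W|^2e^{-|z|^2}$ is governed by the operator $W^*(D)W$ and by exponential polynomials. Their method is to write $\bar z=r^2/z$ in polar coordinates and then move $z$ radially. This separates $z$ and $\bar z$ into two variables that lie on conjugate rays but have unrelated moduli.

We use this separation in the form of a maximum principle. We study a function $h$ through its translates $h(x+v)e^{-v\cdot\bar q}$. Fock space methods take $q=x$ and see only Gaussian growth. Taking $q$ on the ray through $x$, with an unrelated modulus, detects exponential type.

In one variable this suffices. In several variables the zero set of $I$ reaches infinity, and it may look quite different near $x$ and near $q$. The main new step, Theorem 3, corrects $x$ and $q$ until the two local pictures agree.

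The other ingredients have precedents. The limits of translated ideals in Section 3, and their use in an induction on $d$, appear in [BD] with $q=x$. The reduction to exponential type is suggested in [HL, Problem 7.61]; see also [MS]. Lemma 4 and the induction over dimensions in Section 2 are modelled on non-archimedean stratification theory [Ha, HY]. I include proofs of all these steps.

### Classical facts used

- **(F1)** $I\mathcal O$ is the closure of $I$ in $\mathcal O$ (Cartan; see [Hö]).
- **(F2)** $I\mathcal O\cap \mathrm{Exp}=I\,\mathrm{Exp}$ (division with bounds, [Hö, Theorem 7.6.11]).
- **(F3)** $Q(D)\mathcal O=\mathcal O$ for every polynomial $Q\neq0$ [Ma].
- **(F4)** $\|Pf\|^2=\sum_\alpha\|(\partial^\alpha P)^*(D)f\|^2/\alpha!$ in $\mathcal F$, for polynomials $P,f$ [NS1, Sh].

We also use basic semialgebraic geometry [BCR]: cell decomposition, generic smoothness, the inequality $\dim(\overline S\setminus S)<\dim S$, semialgebraic choice, curve selection and Puiseux expansions.

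## 2. A maximum principle that matches position and slope

In this section $\langle\cdot,\cdot\rangle$ is the Euclidean inner product of $\mathbb R^n$.

**Theorem 3.** *Let $u:\mathbb R^n\to\mathbb R$ be continuous, with*
$$\lim_{|x|\to\infty}\big(u(x)-\tfrac12|x|^2\big)=-\infty,\qquad \limsup_{|x|\to\infty}\frac{u(x)}{|x|}=+\infty .$$
*Let $\Gamma:\mathbb R^n\to\mathbb R^N$ be bounded and semialgebraic. Then for every $k\ge1$ there are $x,p,q\in\mathbb R^n$ such that:*

1. *$|x-p|\le1/k$ and $|\Gamma(p)-\Gamma(q)|\le1/k$;*
2. *$k\le|q|\le2|x|$ and $u(x)\ge k|x|$;*
3. *$u(x+v)\le u(x)+\langle q,v\rangle+\frac12|v|^2+1$ for $|v|\le k$.*

### 2.1. Conventions

We work in a saturated nonstandard extension ${}^*\mathbb R$ [LW]. Besides transfer, we use *saturation*: a family of at most continuum many internal conditions is satisfiable if each finite subfamily is.

For $b>0$, write $a=O(b)$ if $a/b$ is finite. Write $a=o(b)$, or $a\ll b$, if $a/b$ is infinitesimal. Write $a\approx b$ if $a-b$ is infinitesimal, and $a\sim b$ if $a/b\approx1$. The standard part is $\operatorname{st}$.

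"Semialgebraic" always means defined over $\mathbb R$, and such sets and maps are identified with their extensions. There are only continuum many of them.

For tuples $a,b$, write $a\equiv b$ if they lie in the same semialgebraic sets. Let $K(a)$ be the set of values $F(a)$ of semialgebraic functions. It is the real closure of $\mathbb R(a)$. If $a\equiv b$, then
$$\sigma:K(a)\to K(b),\qquad F(a)\mapsto F(b),$$
is an isomorphism of ordered fields fixing $\mathbb R$. It therefore preserves $O$, $o$, $\sim$ and standard parts.

Write $a\succeq b$ if $a\equiv b$ and
$$\sigma(c)\le(1+o(1))\,c\qquad\text{for all } c\ge1\text{ in }K(a).$$
If $a\succeq b$, then $G(a)\succeq G(b)$ for every semialgebraic map $G$.

The *monad* of $p$ at scale $r>0$ is $M(p,r)=\{y:|y-p|\ll r\}$. Call it *$j$-generic* if it meets no semialgebraic set of dimension less than $j$.

A *$j$-graph* is a set which, after a permutation of coordinates, has the form
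$$S=\{\gamma(\xi)=(\xi,g(\xi)):\xi\in U\}.$$
Here $U\subset\mathbb R^j$ is open and semialgebraic, and $g$ is semialgebraic and $C^1$ with bounded derivative. A $0$-graph is a point.

Every semialgebraic set of dimension at most $j$ is a finite union of $j$-graphs and a set of dimension less than $j$. To see this, partition its $j$-dimensional smooth part according to the largest Plücker coordinate of the tangent plane. Then take a $C^1$ cell decomposition of each piece over the corresponding coordinate plane.

### 2.2. Generic monads

**Lemma 4.** *Let $M=M(\xi_0,r)\subset{}^*\mathbb R^j$ be $j$-generic. Then $\xi\equiv\xi_0$ for all $\xi\in M$. Every semialgebraic function $F$ defined at $\xi_0$ is $C^2$ on $M$. Either $F$ vanishes on $M$, or*
$$|\nabla F(\xi)|=O(|F(\xi)|/r)\quad\text{and}\quad F(\xi)\sim F(\xi_0)\qquad(\xi\in M).$$

*Proof.* The boundary of a semialgebraic subset of $\mathbb R^j$ has dimension less than $j$, so no segment in $M$ meets it. This gives $\xi\equiv\xi_0$. Generic smoothness gives the $C^2$ property.

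Suppose that $F$ and $\partial_iF$ are nonzero at one point of $M$, hence at all points. Put $G=F/\partial_iF$. We must rule out that $\ell=G(\xi)$ is $o(r)$ for some $\xi\in M$. If it is, define for finite $t$
$$\psi(t)=G(\xi+t\ell e_i)/\ell,\qquad \varphi(t)=F(\xi+t\ell e_i)/F(\xi).$$
Then $\psi(0)=1$, $\psi$ has no finite zero, and $\psi'(t)=\partial_iG(\xi+t\ell e_i)$.

Suppose $\partial_iG$ is not infinitesimal at some point of $M$. Since all points of $M$ are equivalent, there is a real $c>0$ such that $\partial_iG>c$ throughout $M$ or $\partial_iG<-c$ throughout $M$. Then $\psi$ has a finite zero, which is impossible. So $\psi\approx1$. Since $\varphi'/\varphi=1/\psi$, we get $\varphi(t)\approx e^t$ for finite $t$.

On the other hand, $R(\cdot,F(\cdot))=0$ for some nonzero real polynomial $R$. By genericity $R(\xi,\cdot)\not\equiv0$. Hence $R(\xi+t\ell e_i,F(\xi)y)$ is a nonzero polynomial in $(t,y)$, of finite degree, that vanishes on the graph of $\varphi$. Divide it by its largest coefficient and take standard parts. This shows that $e^t$ is algebraic, a contradiction.

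The gradient bound follows. The mean value theorem for $\log|F|$ gives $F(\xi)\sim F(\xi_0)$. ∎

**Lemma 5.** *Let $S$ be a $j$-graph, let $p=\gamma(\xi_0)\in S$, and suppose $M(p,r)$ is $j$-generic. Then $M(\xi_0,r)\subset U$, and on this monad*
$$\|D^2\gamma\|=O(1/r),\qquad D\gamma\approx D\gamma(\xi_0).$$
*Every $a\in S\cap M(p,r)$ satisfies $a\equiv p$, and $F(a)\sim F(p)$ for each semialgebraic $F$ with $F(p)\ne0$.*

*Proof.* Let $Z\subset\mathbb R^j$ be a closed semialgebraic set of dimension less than $j$ that contains $\partial U$. The set $Z'=(\overline S\setminus S)\cup\gamma(Z\cap U)$ has dimension less than $j$. Following a shortest segment from $\xi\in U$ to $Z$ gives
$$\operatorname{dist}(\gamma(\xi),Z')\le\sup\|D\gamma\|\cdot\operatorname{dist}(\xi,Z).$$
So $M(\xi_0,r)$ misses every such $Z$, and is therefore $j$-generic. Apply Lemma 4 to the entries of $D\gamma$ and to $F\circ\gamma$. ∎

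### 2.3. Matching scales

A *gauge* is an internal function $\theta$ on ${}^*[0,\infty)$ such that $\theta(t)=t$ for $t\le 1$, $\theta$ is nondecreasing, and $\theta(t)/t$ is nonincreasing. A gauge is continuous, and $t\sim t'$ implies $\theta(t)\sim\theta(t')$.

We say that $\theta$ *represents* $(a,b)$ if $a\equiv b$ and $\theta(c)\sim\sigma(c)$ for all $c\ge1$ in $K(a)$.

**Lemma 6.**

*(a) If $a\succeq b$, some gauge represents $(a,b)$.*

*(b) If $\theta$ represents $(a,b)$, then $a\succeq b$. Moreover, for every infinite $\tau>0$ there are $r'\sim\tau$ and $s'\sim\theta(\tau)$ with $(a,r')\succeq(b,s')$.*

*Proof.* (a) For a finite set $A$ of elements $\ge1$ of $K(a)$, consider the gauge
$$\theta_A(t)=\min\Big\{t,\ \min_{c'\in A}\sigma(c')\max(1,t/c')\Big\}.$$
At $t=c\in A$, the term with $c'=c$ equals $\sigma(c)$, and the terms with $c'>c$ are larger. The remaining terms are at least $(1-o(1))\sigma(c)$, by the definition of $\succeq$ applied to $c$ and to $c/c'$. So $\theta_A(c)\sim\sigma(c)$ on $A$. Now apply saturation.

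(b) The first assertion follows from $\theta(c)\le c$. If $\tau\sim c$ for some $c\in K(a)$, take $r'=c$ and $s'=\sigma(c)$.

Otherwise $\tau/c$ is infinite or infinitesimal for each positive $c\in K(a)$. We take $r'=\tau$ and $s'=\theta(\tau)$. The number $s'$ is infinite, because $\theta(k)\sim k$ for real $k\ge1$. For each $c\ge1$ in $K(a)$ there are two possibilities:

- $\tau\ge2c$, and then $s'\ge\theta(2c)\sim2\sigma(c)$;
- $\tau\le c/2$, and then $s'\le\theta(c/2)\sim\sigma(c)/2$.

Thus $\sigma$ carries the cut of $\tau$ in $K(a)$ to the cut of $s'$ in $K(b)$. By cell decomposition, $(a,\tau)\equiv(b,s')$. Extend $\sigma$ accordingly.

Let $y\ge1$ lie in $K(a,\tau)$. We must show $\sigma(y)\le(1+o(1))y$. This is clear for finite $y$, so let $y$ be infinite.

There is a nontrivial relation $\sum c_{il}\tau^iy^l=0$ with $c_{il}\in K(a)$. Two of its nonzero terms have the same order of magnitude. Their exponents $l$ differ, by the assumption on $\tau$. Hence either $y\sim c$, or $y\sim(\tau/c)^\beta$, for some positive $c\in K(a)$ and rational $\beta\ne0$.

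In the first case we are done. In the second,
$$\frac{\sigma(y)}y\sim\left(\frac{\theta(\tau)/\tau}{\sigma(c)/c}\right)^{\beta}.$$
If $\beta>0$, then $c<\tau$, and the base is at most $1+o(1)$. For $c\ge1$ this follows from the monotonicity of $\theta(t)/t$. For $c<1$ it follows from $\sigma(c)/c\ge1-o(1)$ and $\theta(\tau)\le\tau$. If $\beta<0$, then $c>\tau$, and monotonicity shows that the base is at least $1-o(1)$. ∎

### 2.4. Contacts

Fix $u$ as in Theorem 3. A *contact* is a tuple $C=(x,p,r,q,s)$ with $r\ge1$, $(p,r)\succeq(q,s)$, $x\in M(p,r)$, and
$$u(x+v)\le u(x)+\langle q,v\rangle+\frac{s}{2r}|v|^2+o(rs)\qquad\text{whenever }|v|=O(r).$$
Informally, the position $p$ is specified at scale $r$, the slope $q$ is specified at scale $s$, and the two match.

A contact $C'=(x',p',r',q',s')$ *refines* $C$ if
$$r'\le r,\quad s'\le s,\quad p'\in M(p,r),\quad q'\in M(q,s),$$
$$u(x')\ge u(x)+\langle q,x'-x\rangle-o(rs).$$
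Refinement is reflexive and transitive, and it implies $M(p',r')\subset M(p,r)$.

Two kinds of refinement are immediate. We may replace $(p,q)$ by $(\tilde p,\sigma(\tilde p))$ for any $\tilde p\in K(p,r)^n\cap M(p,r)$. If $r$ is infinite, we may divide both $r$ and $s$ by a real number $k\ge1$.

The first contact comes from the radial separation of position and slope.

**Lemma 7.** *There is a contact with $s$ infinite, $|p|=r\ge s=|q|$, and $u(x)\ge rs/3$.*

*Proof.* Fix an infinite $R>0$ and an infinitesimal $\delta>0$. By transfer, choose $x_1$ with
$$u(x_1)-R|x_1|>\max\big(0,\max_{|y|\le R}u(y)\big).$$
Choose $\varepsilon>0$ with $\varepsilon|x_1|^{1+\delta}\le R$. Define $\phi$ by $\phi(0)=0$ and
$$\phi'(t)=\min\{t,\max(R,\varepsilon t^{1+\delta})\}.$$
For large $t$, the difference $\phi(t)-t^2/2$ is constant. So $u(y)-\phi(|y|)$ attains its maximum at some point $x$.

Since $\phi(|x_1|)\le R|x_1|$, we have $r:=|x|>R$ and $u(x)\ge\phi(r)$. Put $s=\phi'(r)$, so that $R\le s\le r$. The function $\phi'(t)/t^{1+\delta}$ is nonincreasing. Therefore
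$$\phi(t)-\phi(r)\le\frac{rs}{2+\delta}\big((t/r)^{2+\delta}-1\big)\qquad(t\ge0).$$
Taking $t=0$ gives $u(x)\ge rs/3$. Taking $t=|x+v|$ with $|v|=O(r)$ gives
$$u(x+v)-u(x)\le\frac s{2r}\big(|x+v|^2-|x|^2\big)+o(rs).$$

Put $\nu=\operatorname{st}(x/r)$, $p=r\nu$ and $q=s\nu$. A semialgebraic function that is at least $1$ near $+\infty$ is asymptotic to $ct^\beta$ with $\beta\ge0$. So $r\succeq s$, and hence $(p,r)\succeq(q,s)$. ∎

The next lemma is the main step.

**Lemma 8.** *Let $C$ be a contact with $r$ infinite and $M(p,r)$ $j$-generic. Let $S$ be a $j$-graph. Then $C$ has a refinement $C'$ such that either $r'=1$, or $r'$ is infinite and $M(p',r')\cap S=\emptyset$.*

*Proof.* We may assume that $S$ meets $M(p,r)$. By semialgebraic choice there is $\tilde p\in S\cap K(p)^n$ with $|\tilde p-p|\le\operatorname{dist}(p,S)+1\ll r$. So we may assume $p\in S$.

Since $(p,r)\equiv(q,s)$, we also have $q\in S$, $s$ is infinite, and $M(q,s)$ is $j$-generic. Write $p=\gamma(\xi_1)$ and $q=\gamma(\xi_2)$. Lemma 5 applies at both points, and
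$$L:=\operatorname{st}D\gamma(\xi_1)=\operatorname{st}D\gamma(\xi_2).$$
Write $v=v_T+v_N$ for the decomposition along the range of $L$ and its orthogonal complement. Put $\lambda=s/r$. Let $\theta$ represent $((p,r),(q,s))$.

**Step 1: the barrier.** Choose an infinitesimal $\eta>0$ so large that $\eta^4r\ge1$, $|x-p|\le\eta^4r$, and
$$u(p+v)\le u(x)+\langle q,p+v-x\rangle+\tfrac\lambda2|v|^2+\eta^4rs\qquad(|v|\le r).\tag{1}$$
This is possible because the error term in (1) attains its maximum on the ball $|v|\le r$. Put
$$B=\{y:|y-p|\le\eta r\},$$
$$S_1=\gamma(\{|\xi-\xi_1|\le3\eta r\}),\qquad S_2=\gamma(\{|\xi-\xi_2|\le3\eta s\}).$$
Note that $S\cap B\subset S_1$.

Choose an infinitesimal $\kappa\ge\eta$ such that $\theta(r)\ge(1-\kappa)s$, and $\|D\gamma-L\|\le\kappa$ on both parameter balls. Within either ball,
$$|\gamma(\xi')-\gamma(\xi)-L(\xi'-\xi)|\le\kappa|\xi'-\xi|.\tag{2}$$
Because $S$ is a graph, $|\xi'-\xi|$ is at most $|L(\xi'-\xi)|$ and at most $|\gamma(\xi')-\gamma(\xi)|$.

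Put $\Lambda=(1+\sqrt\kappa)\lambda$ and $\Theta(t)=(1+\sqrt\kappa)\int_0^t\theta$. Define
$$\Psi(y)=\max_{b\in S_2}\Big(\langle b,y-p\rangle-\frac{|b-q|^2}{2\Lambda}\Big),\qquad \Phi(y)=\Psi(y)+\Theta(\operatorname{dist}(y,S_1)).$$
Let $x'$ maximize $u-\Phi$ on $B$.

**Step 2: $x'$ lies deep inside $B$.** Let $p+v\in B$. By (2), $S_2$ contains a point $q+\Lambda v_T+O(\kappa\lambda|v|)$. Hence
$$\Psi(p+v)\ge\langle q,v\rangle+\tfrac\Lambda2|v_T|^2-O(\kappa\lambda|v|^2).$$
A point of $S_1$ nearest to $p+v$ lies within $2|v|$ of $p$. So (2) gives
$$|v_N|-2\kappa|v|\le\operatorname{dist}(p+v,S_1)\le|v|.$$
Also $\theta(t)\ge(1-\kappa)\lambda t$ for $t\le r$. Hence
$$\Theta(\operatorname{dist}(p+v,S_1))\ge\tfrac\Lambda2|v_N|^2-O(\kappa\lambda|v|^2).$$
Adding the two bounds and using $\kappa\ll\sqrt\kappa$, we get
$$\Phi(p+v)\ge\langle q,v\rangle+\big(\tfrac12+\tfrac{\sqrt\kappa}4\big)\lambda|v|^2.$$
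In the other direction,
$$\Phi(x)\le\langle q,x-p\rangle+\tfrac\Lambda2|x-p|^2+\Theta(|x-p|)\le\langle q,x-p\rangle+O(\eta^4rs).$$
Since $u(x')-u(x)\ge\Phi(x')-\Phi(x)$, it follows that
$$u(x')\ge u(x)+\langle q,x'-x\rangle+\big(\tfrac12+\tfrac{\sqrt\kappa}4\big)\lambda|x'-p|^2-O(\eta^4rs).\tag{3}$$
Comparison with (1) gives $\sqrt\kappa\,|x'-p|^2=O(\eta^4r^2)$. As $\sqrt\kappa\ge\eta$, we conclude that $|x'-p|\ll\eta r$.

**Step 3: a paraboloid above $u$ at $x'$.** Let $a\in S_1$ be nearest to $x'$, and let $b\in S_2$ attain the maximum defining $\Psi(x')$. Put
$$\tau=|x'-a|,\qquad t=\max(1,\tau),\qquad\mu=\theta(t)/t.$$
Comparing $a$ with $p$, and $b$ with $q$, gives $\tau\le|x'-p|$ and $|b-q|\le2\Lambda|x'-p|$. Therefore
$$t\ll\eta r,\qquad|a-p|\ll\eta r,\qquad|b-q|\ll\eta s.$$
Since $\mu\ge\theta(r)/r$, we also have $\Lambda\le(1+o(1))\mu$.

Both $a$ and $b$ are interior extremum points. So $x'-a$ is normal to $S$ at $a$, and
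$$\omega=x'-p-(b-q)/\Lambda$$
is normal to $S$ at $b$. Note that $|\omega|\ll r$.

Let $|v|=O(t)$, so that $x'+v\in B$. If $b+\beta\in S_2$ attains the maximum defining $\Psi(x'+v)$, then
$$\Psi(x'+v)=\Psi(x')+\langle b,v\rangle+\langle\beta,\omega\rangle+\langle\beta,v\rangle-\frac{|\beta|^2}{2\Lambda}.$$
On the parameter ball of $S_2$ we have $\|D^2\gamma\|=O(1/s)$. Taylor's formula and the normality of $\omega$ give
$$|\langle\beta,\omega\rangle|=O(|\omega||\beta|^2/s)=o(|\beta|^2/\Lambda).$$
By (2), $\langle\beta,v\rangle\le|\beta|(|v_T|+\kappa|v|)$. Maximizing over $|\beta|$, we obtain
$$\Psi(x'+v)\le\Psi(x')+\langle b,v\rangle+\tfrac\mu2|v_T|^2+o(\mu t^2).\tag{4}$$

Next, (2) shows that $S_1$ contains a point $a+v_T+o(t)$. The normality of $x'-a$ gives $|(x'-a)_T|=o(t)$. Hence
$$\operatorname{dist}(x'+v,S_1)^2\le\tau^2+2\langle x'-a,v\rangle+|v_N|^2+o(t^2).$$
The function $w\mapsto\Theta(\sqrt w)$ is increasing and concave. Its derivative at $w=\tau^2$ is $(1+\sqrt\kappa)\mu/2$. So
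$$\Theta(\operatorname{dist}(x'+v,S_1))\le\Theta(\tau)+\mu\langle x'-a,v\rangle+\tfrac\mu2|v_N|^2+o(\mu t^2).\tag{5}$$
Add (4) and (5), and use the maximality of $x'$. For $|v|=O(t)$ this gives
$$u(x'+v)\le u(x')+\langle b+\mu(x'-a),v\rangle+\tfrac\mu2|v|^2+o(\mu t^2).\tag{6}$$

**Step 4: the new contact.** By Lemma 5, $a\equiv p\equiv q\equiv b$. For semialgebraic $F$ with $F(a)\ge1$, the same lemma gives
$$\theta(F(a))\sim\theta(F(p))\sim F(q)\sim F(b).$$
So $\theta$ represents $(a,b)$.

If $\tau$ is finite, then $\mu\approx1$, and we put $r'=s'=1$. If $\tau$ is infinite, take $r',s'$ from Lemma 6(b). In both cases $(a,r')\succeq(b,s')$, $s'/r'\sim\mu$, and $r'$ has the same order of magnitude as $t$. Put
$$\nu=\operatorname{st}\frac{x'-a}{r'},\qquad p'=a+r'\nu,\qquad q'=b+s'\nu.$$
Then $(p',r')\succeq(q',s')$, $x'\in M(p',r')$, and $b+\mu(x'-a)=q'+o(s')$. By (6), $C'=(x',p',r',q',s')$ is a contact.

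We have $r'\ll r$. We also have $s'\ll s$, because $\theta(t)\le\theta(r/k)\sim s/k$ for every real $k\ge1$. So $p'\in M(p,r)$ and $q'\in M(q,s)$. Together with (3), this shows that $C'$ refines $C$.

Finally, if $\tau$ is infinite, then $M(p',r')=M(x',\tau)$ lies in $B$ and misses $S_1$. It therefore misses $S$. ∎

### 2.5. Proof of Theorem 3

Let $C_0=(x,p,r,q,s)$ be the contact of Lemma 7. We claim that it has a refinement with $r'=1$.

Suppose not. We construct refinements $C_j$ of $C_0$, for $j=0,\dots,n+1$, with infinite scale and $j$-generic monad. The contact $C_0$ itself serves for $j=0$.

Given $C_j$, let $Z$ be a semialgebraic set of dimension at most $j$. Write it as a finite union of $j$-graphs and a set of smaller dimension. Apply Lemma 8 to these graphs one after another. The monads are nested, so they remain $j$-generic. We obtain a refinement of $C_j$ with infinite scale whose monad misses $Z$. After dividing both scales by a real constant, we have $\operatorname{dist}(p',Z)\ge r'$.

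Now consider the following requirements on a tuple $C'$:

- it is a contact refining $C_j$;
- $r'$ is infinite;
- $\operatorname{dist}(p',Z)\ge r'$ for *every* semialgebraic $Z$ of dimension at most $j$.

These form a family of continuum many internal conditions. For example, the contact inequality says that for each standard $k$ it holds for all $|v|\le kr'$ with error $r's'/k$. The relation $\succeq$ gives one condition for each semialgebraic set, and one for each semialgebraic function and each $k$.

The preceding paragraph shows that every finite subfamily is satisfiable. Saturation therefore gives $C_{j+1}$. But no monad in ${}^*\mathbb R^n$ is $(n+1)$-generic. This contradiction proves the claim.

For a refinement with $r'=1$ we have $s'=1$ and $x'\approx p'$. Since $p'\equiv q'$ and $\Gamma$ is bounded, $\Gamma(p')\approx\Gamma(q')$. Moreover $|x'|\sim r$, $|q'|\sim s$, and $u(x')\ge rs/4$. Thus $x',p',q'$ satisfy statements 1–3 for every standard $k$. Transfer completes the proof. ∎

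## 3. Limits of translated ideals

Let $\mathcal P_m$ be the space of polynomials of degree at most $m$. For an ideal $I$ and $x\in\mathbb C^d$, put
$$I(x)=\{P(x+\cdot):P\in I\},\qquad I_m(x)=I(x)\cap\mathcal P_m.$$
The dimension of $I_m(x)$ does not depend on $x$. We identify subspaces of $\mathcal P_m$ with their orthogonal projections. Then $x\mapsto I_m(x)$ is a bounded semialgebraic map on $\mathbb C^d=\mathbb R^{2d}$.

Suppose that $I_m(x_k)\to J_m$ as $k\to\infty$, for every $m$. Then $J_m\subset J_{m+1}$ and $z_iJ_m\subset J_{m+1}$. So $J=\bigcup_mJ_m$ is an ideal.

**Lemma 9** (compare [BD]).

*(a) If $F_k\in I(x_k)\mathcal O$ and $F_k\to H$ in $\mathcal O$, then $H\in J\mathcal O$.*

*(b) If $|x_k|\to\infty$, then after a unitary change of coordinates $J$ is generated by polynomials independent of $z_d$.*

*Proof.* We may assume $I\ne0$.

(a) Let $\Delta_m$ be the set of lexicographic leading exponents of nonzero elements of $J_m$. Then $\#\Delta_m=\dim J_m=\dim I_m(x_k)$.

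Apply Dickson's lemma to the set $\{(m-|\alpha|,\alpha):m\ge0,\ \alpha\in\Delta_m\}\subset\mathbb N^{d+1}$. It gives finitely many pairs $(m_i,\alpha_i)$, with $\alpha_i\in\Delta_{m_i}$, such that each $\alpha\in\Delta_m$ can be written
$$\alpha=\alpha_i+\beta,\qquad \beta\in\mathbb N^d,\quad m_i+|\beta|\le m.$$
Choose $Q_i\in J_{m_i}$ with leading term $z^{\alpha_i}$. Choose $G_{ik}\in I_{m_i}(x_k)$ with $G_{ik}\to Q_i$.

Put $\|F\|_\rho=\sum|F_\alpha|\rho^\alpha$, where $\rho=(t^{N^{d-1}},\dots,t^N,t)$. For a fixed large $N$ and all large $t$,
$$\|Q_i-z^{\alpha_i}\|_\rho\le\tfrac14\rho^{\alpha_i}\quad\text{for all }i.$$
These norms define the topology of $\mathcal O$. Fix one of them. For large $k$ we have $\|G_{ik}-z^{\alpha_i}\|_\rho\le\frac12\rho^{\alpha_i}$.

For each $\alpha\in\Delta_m$, choose a representation as above and put $B_\alpha=z^\beta G_{ik}\in I_m(x_k)$. Then
$$\Big\|\sum c_\alpha B_\alpha\Big\|_\rho\ge\tfrac12\sum|c_\alpha|\rho^\alpha .$$
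So the $B_\alpha$ are independent, and by the dimension count they form a basis of $I_m(x_k)$.

Replacing each $G_{ik}$ by $Q_i$ shows that every $F\in I_m(x_k)$ lies within $\varepsilon_k\|F\|_\rho$ of $J$, where
$$\varepsilon_k=2\max_i\rho^{-\alpha_i}\|G_{ik}-Q_i\|_\rho\to0.$$
This bound does not depend on $m$, so it extends by density to all $F\in I(x_k)\mathcal O$. Hence $H$ lies in the closure of $J$, and (F1) applies.

(b) Choose $m$ such that $J_m$ generates $J$. By curve selection at infinity, there is a semialgebraic curve $\zeta(t)$, defined for large $t$, with $|\zeta(t)|=t$ and $I_m(\zeta(t))\to J_m$. Its Puiseux expansion shows that $\zeta'(t)$ tends to a unit vector $\nu$.

For real $c$, the space $I_m(\zeta(t+c))$ is the translate of $I_m(\zeta(t))$ by $\zeta(t+c)-\zeta(t)$, which tends to $c\nu$. So $J_m$ is invariant under translation by $c\nu$. Hence $J$ is stable under $\partial_\nu=\sum\nu_i\partial_{z_i}$.

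Choose unitary coordinates with $\nu=e_d$. If $F=\sum_l F_l(z_1,\dots,z_{d-1})z_d^l$ lies in $J$, repeated differentiation shows that its top coefficient lies in $J$. By descending induction, all $F_l$ lie in $J$. ∎

## 4. Proof of Theorem 1

Let $(U_d)$ be the statement that $I\mathcal O\cap\mathcal N(I)=\{0\}$ for every ideal in $d$ variables. The statement $(U_0)$ is trivial.

Unitary changes of coordinates are harmless, since for unitary $U$
$$(P\circ U)^*(D)(h\circ U)=(P^*(D)h)\circ U.$$

**Proposition 10.** *Assume $(U_{d-1})$. Let $I,I'$ be ideals in $d$ variables such that, for each $m$,*
$$\|I_m(q)-I'_m(q)\|\to0\qquad\text{as }|q|\to\infty.$$
*If $h\in\mathcal F\cap\mathcal N(I')$ and $h-g\in I\mathcal O$ for some $g\in \mathrm{Exp}$, then $h\in \mathrm{Exp}$.*

*Proof.* Suppose $h\notin \mathrm{Exp}$. Since $h\in\mathcal F$, we have $|h(z)|e^{-|z|^2/2}\to0$ at infinity. So $u=\log^+|h|$ satisfies the hypotheses of Theorem 3 on $\mathbb R^{2d}$, where $\langle q,v\rangle=\operatorname{Re}(v\cdot\bar q)$.

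For each $k$, apply that theorem with $\Gamma=(I_0(\cdot),\dots,I_k(\cdot))$ to get points $x_k,p_k,q_k$. Pass to a subsequence along which $I_m(p_k)\to J_m$ for every $m$. By statements 1 and 2 of the theorem, $|x_k|\to\infty$ and
$$I_m(x_k)\to J_m,\qquad I'_m(q_k)\to J_m .$$
Thus the position and the slope produce the *same* limit ideal $J$.

Put
$$H_k(v)=\frac{h(x_k+v)\,e^{-v\cdot\bar q_k}}{h(x_k)}.$$
By statement 3, $|H_k(v)|\le e^{1+|v|^2/2}$ for $|v|\le k$. By Montel's theorem we may assume $H_k\to H$ in $\mathcal O$. Then $H(0)=1$.

If $P\in I'$ and $Q=P(q_k+\cdot)$, then $Q^*(D)=P^*(D+\bar q_k)$, and this operator annihilates $H_k$. So $H_k\in\mathcal N(I'(q_k))$. Passing to the limit gives $H\in\mathcal N(J)$.

Next, $|h(x_k)|\ge e^{k|x_k|}$ and $|q_k|\le2|x_k|$. Since $g$ has exponential type,
$$\frac{g(x_k+v)\,e^{-v\cdot\bar q_k}}{h(x_k)}\to0$$
locally uniformly in $v$. So $H$ is also the limit of the functions
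$$\frac{(h-g)(x_k+v)\,e^{-v\cdot\bar q_k}}{h(x_k)}\in I(x_k)\mathcal O.$$
Lemma 9(a) gives $H\in J\mathcal O$.

By Lemma 9(b), we may assume that $J$ is generated by an ideal $J'\subset\mathbb C[z_1,\dots,z_{d-1}]$. The restriction of $H$ to $\{z_d=0\}$ lies in $J'\mathcal O(\mathbb C^{d-1})\cap\mathcal N(J')$ and equals $1$ at the origin. This contradicts $(U_{d-1})$. ∎

We pass from $\mathrm{Exp}$ to $\mathcal O$ by duality. Let $E_b$ be the Banach space of entire functions with finite norm $\|g\|_{E_b}=\sup|g(z)|e^{-b|z|}$. Cauchy's estimates give $\alpha!|g_\alpha|\le(eb)^{|\alpha|}\|g\|_{E_b}$. So the pairing $(f,g)=\sum\alpha!f_\alpha\overline{g_\alpha}$ is defined for $f\in\mathcal O$ and $g\in E_b$, with
$$|(f,g)|\le\|g\|_{E_b}\sum_\alpha|f_\alpha|(eb)^{|\alpha|}.\tag{7}$$
It satisfies $(f,Pg)=(P^*(D)f,g)$ and $(f,e_w)=f(w)$, where $e_w(z)=e^{z\cdot\bar w}$. Testing against $z^\alpha P$ shows that $I^\perp=\mathcal N(I)\cap\mathcal F$.

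**Lemma 11.** *Let $A$ be a bounded operator on $\mathcal F$ with $A(\mathrm{Exp})\subset \mathrm{Exp}$. Then its adjoint extends to a continuous operator on $\mathcal O$, given by $(A^*f)(w)=(f,Ae_w)$.*

*Proof.* Fix $a>0$. The space $E_a$ embeds continuously in $\mathcal F$. So the sets
$$\{g\in E_a:|Ag(z)|\le be^{b|z|}\text{ for all }z\},\qquad b\in\mathbb N,$$
are closed, and they cover $E_a$. By Baire's theorem, $A:E_a\to E_b$ is bounded for some $b$.

For $|w|\le a$ we have $\|e_w\|_{E_a}\le1$. Hence (7) bounds $\sup_{|w|\le a}|(f,Ae_w)|$ by a continuous seminorm of $f\in\mathcal O$. The formula agrees with the adjoint on polynomials, and these are dense in $\mathcal O$. ∎

*Proof of Theorem 1.* We use induction on $d$, assuming $(U_{d-1})$. Write $\Pi=\Pi_I$.

Let $g\in \mathrm{Exp}$ and $h=\Pi g$. Then $h\in\mathcal F\cap\mathcal N(I)$. The difference $g-h$ lies in the Fock closure of $I$, hence in $I\mathcal O$ by (F1). Proposition 10 with $I'=I$ gives $h\in \mathrm{Exp}$. By (F2),
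$$g-\Pi g\in I\,\mathrm{Exp}.\tag{8}$$

By Lemma 11, $\Pi=\Pi^*$ extends continuously to $\mathcal O$. Approximating $f\in\mathcal O$ by polynomials and using (F1), we get
$$\Pi f\in\mathcal N(I),\qquad f-\Pi f\in I\mathcal O.$$
Since $\Pi$ vanishes on $I$, it vanishes on $I\mathcal O$.

Now let $f\in\mathcal N(I)$ and $w\in\mathbb C^d$. By (8), we can write $e_w-\Pi e_w=\sum P_ig_i$ with $P_i\in I$ and $g_i\in \mathrm{Exp}$. Then
$$f(w)-(\Pi f)(w)=\sum(f,P_ig_i)=\sum(P_i^*(D)f,g_i)=0.$$
So $\Pi$ is the identity on $\mathcal N(I)$.

Therefore $\mathcal O=I\mathcal O\oplus\mathcal N(I)$. This includes $(U_d)$ and closes the induction. The decomposition of $\mathrm{Exp}$ follows from (8).

For $I=(P)$ with $P\ne0$, the decomposition shows that $P^*(D)$ maps $P\mathcal O$ bijectively onto $P^*(D)\mathcal O$. By (F3), that space is $\mathcal O$. This is Conjecture A. ∎

## 5. Proof of Theorem 2

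Let $P$ be homogeneous of degree $\ell\ge1$.

**Reduction.** After a unitary change of coordinates, $P$ depends only on $z'\in\mathbb C^{d'}$, and $\partial_\nu P\not\equiv0$ for every nonzero $\nu\in\mathbb C^{d'}$. Suppose the theorem holds on $\mathbb C^{d'}$. The inverse operator is then continuous, by the open mapping theorem, so it preserves holomorphic dependence on the remaining variables. We may therefore assume $d'=d$.

**A bounded operator on $\mathcal F$.** The linear forms $\partial^\alpha P$ with $|\alpha|=\ell-1$ have no common nonzero root, so they span all linear forms. Keep only the terms with $|\alpha|\ge\ell-1$ in (F4). For $f$ homogeneous of degree $m$, this gives
$$\|Pf\|^2\ge c\Big(\|f\|^2+\sum_i\|\partial_{z_i}f\|^2\Big)=c(m+1)\|f\|^2,$$
with $c>0$ independent of $m$.

Thus $T=P^*(D)P$ preserves degrees, and $T\ge c(m+1)$ in degree $m$. The operator $V=PT^{-1}$ raises degrees by $\ell$, and in degree $m$
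$$\|Vf\|^2=(T^{-1}f,f)\le\frac{\|f\|^2}{c(m+1)}.$$
Hence $\|V^j\|\le(c^jj!)^{-1/2}$ on $\mathcal F$. With $\Pi=\Pi_{(P)}$, the operator
$$A=\sum_{j\ge0}V^j\Pi$$
is therefore bounded on $\mathcal F$. Since $P^*(D)V$ is the identity and $P^*(D)\Pi=0$, the function $h=Ag$ satisfies
$$(P^*(D)-1)h=0,\qquad h-g\in P\mathcal O .$$

**$A$ preserves $\mathrm{Exp}$.** Take $I=(P)$ and $I'=(P-1)$. The homogeneous part of degree $\ell-1$ of $P(q+\cdot)$ is $\partial_qP$, whose norm tends to infinity with $|q|$. So the lines spanned by $P(q+\cdot)$ and $P(q+\cdot)-1$ approach each other.

For $m\ge\ell$, the map $[Q]\mapsto Q\mathcal P_{m-\ell}$ is continuous on the compact projective space of $\mathcal P_\ell$. Hence $\|I_m(q)-I'_m(q)\|\to0$. For $m<\ell$ both spaces are zero. Theorem 1 supplies $(U_{d-1})$, so Proposition 10 gives $A(\mathrm{Exp})\subset \mathrm{Exp}$. By Lemma 11, $A^*$ extends continuously to $\mathcal O$.

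**$A^*$ is the required projection.** On polynomials, $V^*=T^{-1}P^*(D)$ lowers degrees, and
$$V^*(Pf)=f,\qquad\Pi f=f-PV^*f.$$
So for a polynomial $f$ the following sums are finite:
$$A^*f=\sum_{j\ge0}\Pi V^{*j}f=f-(P-1)\sum_{j\ge1}V^{*j}f.$$
These formulas show that
$$P^*(D)A^*f=0,\qquad f-A^*f\in(P-1)\mathcal O,\qquad A^*((P-1)f)=0.$$
By continuity and (F1), the same three statements hold for all $f\in\mathcal O$.

If $P^*(D)f=0$, then by homogeneity each Taylor polynomial of $f$ is annihilated by $P^*(D)$, hence by $V^*$. So $A^*f=f$. Therefore
$$\mathcal O=(P-1)\mathcal O\oplus\ker P^*(D),$$
and (F3) completes the proof. ∎
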